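\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\x}{\mathbf x}
\newcommand{\E}{\mathbb E}
\newcommand{\us}{\underline s}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\TV}{TV}

\title{Minimax estimation of the population spectral distribution\\ from high-dimensional data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quotation}
\noindent{\it Abstract:}
We determine how accurately the spectral distribution of a $p\times p$ covariance matrix of norm at most one can be estimated from $n$ observations. Under a fourth moment condition, the minimax risk in the Wasserstein distance $W_q$ is of order
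\[
\min\Big\{1,\sqrt{p/n}\Big\}\,\min\Big\{1,\frac{q\log(e+p/n)}{\log(ep)}\Big\},
\]
uniformly in $n\ge1$, $p\ge 1$ and $1\le q\le\infty$. When $n=o(p)$ and consistent estimation is possible, the $W_1$ risk is asymptotic to $(\pi/8)\log(p/n)/\log p$. We also show that the least squares estimator of Li, Chen, Qin, Yao and Bai needs no parametric model: with a suitable net it attains the minimax rate whenever $p/n$ is bounded below.
\end{quotation}

\section{Introduction}

Consider independent copies $\x_1,\dots,\x_n$ of a centred random vector $\x$ in $\mathbb R^p$ or $\mathbb C^p$, whose covariance matrix $\Sigma_p$ has eigenvalues $\sigma_1\le\dots\le\sigma_p$. Our target is the {\em population spectral distribution} (PSD)
\[
H_p=\frac1p\sum_{i=1}^p\delta_{\sigma_i}.
\]
If $p$ is comparable to $n$, the eigenvalues of $S_n=n^{-1}\sum_j\x_j\x_j^*$ give only a blurred picture of $H_p$. The blurring is described by the Mar\v cenko--Pastur (MP) equation \citep{MP67,Sil95}, and recovering $H_p$ is an ill-posed inverse problem.

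\citet{EK08} inverted the MP equation on a net of complex points and proved consistency, and \citet{BCY10} studied moment estimators in parametric models. \citet{Li13} moved the equation to the real line and fitted it by least squares. Their main results state that this estimator is strongly consistent for two parametric families, finite mixtures of point masses and finite Laguerre expansions. \citet{LW15} gave another consistent nonparametric estimator. None of these works provides a rate for a general PSD.

To our knowledge, the best such rate is due to \citet{KV17}. They estimate the first $k$ moments of $H_p$ without bias. Their error bound in $W_1$ contains a term $1/k$ and a stochastic term with a factor $k^{O(k)}$, which gives $\log\log p/\log p$ when $p\asymp n$. Their lower bound concerns a single moment and not the PSD. Smooth functionals of $H_p$ can be estimated much faster, see \citet{Kol24} and \citet{Dei25}. The latter paper suggests, on numerical evidence, that no rate better than $1/\log n$ may be achievable for the distribution function.

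Optimal rates are known in two neighbouring problems. \citet{TV21} treat the singular values of a matrix observed in additive Gaussian noise, and remark that their approach might extend to covariance matrices. \citet{BST26} obtain the optimal copy complexity for the spectrum of a quantum state, matching a lower bound of Wang.

This paper finds the order of the minimax risk for the PSD for every sample size, every dimension and every Wasserstein distance. For $p\asymp n$ the $W_1$ rate is $1/\log p$, which removes the iterated logarithm from the bound of \citet{KV17} and shows that no further gain is possible. For $n=o(p)$ we also find the exact constant in $W_1$. Finally, we prove that the estimator of \citet{Li13}, run without a model, is rate optimal when $p/n$ is bounded below.

Several of our tools come from the works above. The unbiased cycle statistics are those of \citet{LNW14} and \citet{KV17}. Weighted matching of Chebyshev moments is analysed in \citet{MMRS25}. In the quantum problem, \citet{BST26} use Chebyshev polynomials of an enlarged interval, bound variances by scalar derivatives through an orthogonal decomposition, and exploit the equal weights of the eigenvalues. Our upper bound shares these three features. The reduction of the lower bound to a rank one problem with moment-matching priors is taken from \citet{TV21}, and the rank one likelihood computation is of the kind used by \citet{OMH13}.

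Section 2 states the assumptions and the minimax theorems. Section 3 describes two estimators and gives their rates. All proofs are in Section 4.

\section{The minimax risk}

We write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and fix $\kappa\ge2$.

\medskip\noindent{\em Assumption} (a).\quad $\|\Sigma_p\|\le1$.

\medskip\noindent{\em Assumption} (b).\quad $\Var(\x^*A\x)\le\kappa\|A\|_F^2$ for every Hermitian matrix $A$.

\medskip\noindent For one result the following weaker condition is enough.

\medskip\noindent{\em Assumption} (b$'$).\quad For some $\tau\in(0,1/2]$ and every Hermitian $A$,
\[
\E|\x^*A\x-\tr A\Sigma_p|\le\kappa p^{1-\tau}\|A\|.
\]

Suppose that (a) holds and that $\x=\Sigma_p^{1/2}w$, where $w$ has independent standardized entries. Expanding the variance shows that (b) holds with $\kappa=\max\{2,\max_i\E|w_i|^4-1\}$, so Gaussian vectors satisfy it with $\kappa=2$. If only the moments of order $2+\eta$ are bounded, $0<\eta\le2$, then (b$'$) holds with $\tau=\eta/(2+\eta)$ and a suitable $\kappa$. To see this, bound the off-diagonal part of the quadratic form in $L^2$ and the diagonal part by the von Bahr--Esseen inequality.

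Let $Q_H$ be the quantile function of $H$, and put $W_q(H,H')=\|Q_H-Q_{H'}\|_{L^q(0,1)}$. For two PSDs this is the normalized $\ell^q$ distance between the sorted eigenvalues. The minimax risk is
\[
R_q(n,p)=\inf_{\widehat H}\ \sup\ \E\,W_q(\widehat H,H_p),
\]
where the supremum is over all laws of $\x$ satisfying (a) and (b). Set
\[
\gamma=\frac pn,\qquad L=\min\{1,\sqrt\gamma\},\qquad \Lambda=\frac{\log(ep)}{\log(e+\gamma)},\qquad
\rho_q=L\min\Big\{1,\frac q\Lambda\Big\}.
\]

\begin{theorem}\label{th:rate}
There are an absolute constant $c>0$ and a constant $C=C(\kappa)$ such that, for all $n,p\ge1$ and $1\le q\le\infty$,
\[
c\,\rho_q\le R_q(n,p)\le C\rho_q .
\]
The lower bound holds already for real Gaussian observations.
\end{theorem}

\begin{theorem}\label{th:const}
If $p/n\to\infty$ and $\log(p/n)/\log p\to0$, then
\[
R_1(n,p)=\Big(\frac\pi8+o(1)\Big)\frac{\log(p/n)}{\log p}.
\]
The same is true when the supremum is restricted to real Gaussian laws.
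\end{theorem}

We add four comments.
\begin{enumerate}
\item For fixed finite $q$ and $n\ge p$, the rate is $\sqrt{p/n}/\log(ep)$. Thus the spectrum can be estimated better than the operator norm rate $\sqrt{p/n}$ suggests, by exactly one logarithm, however large $n$ is. The gain shrinks linearly in $q$ and disappears at $q\asymp\log(ep)$.
\item As $p\to\infty$, $R_1(n,p)\to0$ if and only if $n\ge p^{1-o(1)}$. The condition under which \citet{KV17} prove consistency is therefore necessary. Theorem \ref{th:const} covers every sequence with $n=o(p)$ along which the risk vanishes.
\item By scaling, the assumption $\|\Sigma_p\|\le b$, with $\kappa b^2$ in (b), multiplies the risk by $b$. Some bound on the scale is thus needed for the risk to be finite. The Laguerre model of \citet{Li13} has unbounded support and is not covered.
\item We do not determine the leading constant when $p/n$ stays bounded, or when $q>1$.
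\end{enumerate}

\section{Estimation}

\subsection{The methods}

The first estimator works for all $n$ and $p$. Let $T_k$ be the Chebyshev polynomial of degree $k$ and put $t_k(t)=T_k(t-1/2)$. Let $K=\lfloor\varepsilon\Lambda/L\rfloor$, where $\varepsilon=\varepsilon(\kappa)\in(0,1/2]$ is specified in Section \ref{sec:pfC}. We check there that $K\le n$. Write $n^{\underline k}=n(n-1)\cdots(n-k+1)$ and $p^{\overline k}=p(p+1)\cdots(p+k-1)$.

\begin{itemize}
\item[S1.] Compute a median-of-means pilot estimate. If $n<4p$, set $\widetilde\Sigma=0$. Otherwise form $4p$ disjoint blocks of $\lfloor n/(4p)\rfloor$ observations, and fix a $1/4$-net $\mathcal N$ of the unit sphere of $\mathbb C^p$ with at most $81^p$ points. For $v\in\mathcal N$ let $m_v$ be a median of the block means of $|v^*\x_i|^2$. Let $\widetilde\Sigma$ minimize $\max_{v\in\mathcal N}|v^*Av-m_v|$ over $0\le A\le I$. Denote by $\widetilde H$ the spectral distribution of $\widetilde\Sigma$.
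\item[S2.] For $1\le k\le n$ put
\[
\hat\alpha_k=\frac1{p\,n^{\underline k}}\sum_{i_1,\dots,i_k\ \rm distinct}\tr\big(\x_{i_1}\x_{i_1}^*\cdots\x_{i_k}\x_{i_k}^*\big).
\]
For a real polynomial $f(t)=\sum_kf_kt^k$ of degree at most $n$, let $U(f)=f_0+\sum_{k\ge1}f_k\hat\alpha_k$. This is a real, unbiased estimate of $\int f\,dH_p$.
\item[S3.] Among the distributions $H=p^{-1}\sum_{i=1}^p\delta_{a_i}$ with $a_i\in[0,1]$, let $\widehat H_{\rm C}$ minimize
\[
J(H)=\frac{W_\infty(H,\widetilde H)}L+\frac{p^{7/8}}{\sqrt L}\bigg\{\sum_{k=1}^K\frac1{k^2}\Big(U(t_k)-\int t_k\,dH\Big)^2\bigg\}^{1/2}.
\]
\end{itemize}

The second estimator is that of \citet{Li13} with the parametric model removed. Let $\lambda_1,\dots,\lambda_p$ be the eigenvalues of $S_n$, and for $u<0$ let
\[
\us_n(u)=-\frac{1-\gamma}u+\frac1n\sum_{l=1}^p\frac1{\lambda_l-u}.
\]
This is the Stieltjes transform of the spectral distribution of the $n\times n$ matrix $(\x_i^*\x_j/n)$. Take the net $u_j=-5-5j/m$, $1\le j\le m$, and put $s_j=\us_n(u_j)$. The residuals in the MP equation are
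\[
r_j(H)=u_j+\frac1{s_j}-\gamma\int\frac{t}{1+ts_j}\,dH(t).
\]
Let $\widehat H_{\rm MP}$ minimize $\sum_jr_j(H)^2$ over all distributions on the grid $\{0,1/p,\dots,1\}$. All minimizers are chosen measurably.

\subsection{Rates of convergence}

\begin{theorem}\label{th:C}
Under (a) and (b), $\E W_q(\widehat H_{\rm C},H_p)\le C(\kappa)\rho_q$ for all $n,p\ge1$ and $1\le q\le\infty$.
\end{theorem}

\begin{theorem}\label{th:MP}
Assume (a).
\begin{itemize}
\item[{\rm(1)}] If (b$'$) holds, $p/n\ge\gamma_0>0$ and $m\ge\log(en)$, then for all $1\le q\le\infty$,
\[
\E W_q(\widehat H_{\rm MP},H_p)\le C(\kappa,\tau,\gamma_0)\,\rho_q .
\]
\item[{\rm(2)}] Suppose instead that $\x_j=\Sigma_p^{1/2}(w_{ij})_{i\le p}$ for an infinite i.i.d.\ array with mean $0$ and variance $1$. If $p/n$ has a limit in $(0,\infty)$, $H_p\to H$ weakly and $m\to\infty$, then $W_q(\widehat H_{\rm MP},H)\to0$ almost surely for every $q<\infty$.
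\end{itemize}
\end{theorem}

Neither estimator depends on $q$. The estimator $\widehat H_{\rm MP}$ solves a convex quadratic program in $p+1$ variables and uses no knowledge of $\kappa$ or $\tau$. We do not claim that $\widehat H_{\rm C}$ can be computed efficiently.

\section{Proofs}

Constants $c,C$ may change from line to line. They are absolute in Lemma \ref{le:smooth}, in Proposition \ref{pr:stab} and in the lower bound of Theorem \ref{th:rate}. Elsewhere they may depend on $\kappa,\tau,\gamma_0$. We write $\Sigma=\Sigma_p$ and $\Gamma=e+\gamma$, and use the elementary bounds
\begin{equation}\label{eq:Lam}
\Lambda\le\log(ep),\qquad \Lambda\le2+\frac{\log n}{\log\Gamma},\qquad \Lambda\ge1\ \text{ if }p\ge2 .
\end{equation}
We begin with four lemmas. The first is the classical theorem of Favard and Akhiezer--Krein, see \citet[Chapter 7]{DL93}.

\begin{lemma}\label{le:fav}
For each $K$ there are numbers $\phi_1,\dots,\phi_K\in[0,1]$ such that every even, $2\pi$-periodic, $1$-Lipschitz function $g$ with cosine coefficients $a_k$ satisfies
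\[
\sup_\theta\Big|g(\theta)-\frac{a_0}2-\sum_{k=1}^K\phi_ka_k\cos k\theta\Big|\le\frac{\pi}{2(K+1)}.
\]
\end{lemma}

\begin{lemma}\label{le:var}
Assume (a) and (b). Let $f$ be a real polynomial of degree $k\le n$, and put $M_j=\max_{[0,1]}|f^{(j)}|/j!$. Then
\[
p^2\Var U(f)\le\sum_{j=1}^kj\kappa^j\,\frac{p^{\overline j}}{n^{\underline j}}\,M_j^2 .
\]
\end{lemma}

\begin{proof}
Work in an eigenbasis of $\Sigma$, and write $\x_i\x_i^*=\Sigma+Y_i$. Expanding the products in S2 gives
\[
pU(f)-\tr f(\Sigma)=\sum_{j=1}^k\frac1{n^{\underline j}}\sum_{i_1,\dots,i_j\ \rm distinct}B_j(Y_{i_1},\dots,Y_{i_j}),
\]
where
\begin{align*}
B_j(A_1,\dots,A_j)&=\sum_{h\ge j}f_h\sum_{l_0+\dots+l_j=h-j}\tr(\Sigma^{l_0}A_1\Sigma^{l_1}\cdots A_j\Sigma^{l_j})\\
&=\sum_{a_1,\dots,a_j}f[\sigma_{a_1},\dots,\sigma_{a_j},\sigma_{a_1}]\,(A_1)_{a_1a_2}\cdots(A_j)_{a_ja_1}.
\end{align*}
The bracket is a divided difference of order $j$, so its modulus is at most $M_j$. Let $D_j$ be the sum of $B_j$ over all $j!$ orderings of its arguments. Terms belonging to different sets $\{i_1,\dots,i_j\}$ are orthogonal, because the $Y_i$ are independent and centred. Hence
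\begin{equation}\label{eq:hoef}
p^2\Var U(f)=\sum_{j=1}^k\frac{\E|D_j(Y_1,\dots,Y_j)|^2}{j!\,n^{\underline j}}.
\end{equation}

Splitting a matrix into Hermitian and skew-Hermitian parts, (b) shows that $A\mapsto\tr(AY_1)$ has norm at most $\sqrt\kappa$ from the Frobenius norm to $L^2$. Its $j$th tensor power has norm at most $\kappa^{j/2}$. So $\E|D_j(Y_1,\dots,Y_j)|^2$ is at most $\kappa^j$ times the sum of the squared moduli of the coefficients of $D_j$.

Each cyclic permutation $\omega$ of $\{1,\dots,j\}$ arises from $j$ orderings. The coefficient of $\prod_l(A_l)_{a_lb_l}$ therefore has modulus at most $jM_j\,\#\{\omega:b=a\circ\omega\}$. If ${\rm cyc}$ denotes the number of cycles, then
\[
\sum_{a,b}\big(\#\{\omega:b=a\circ\omega\}\big)^2=\sum_{\omega,\omega'}p^{{\rm cyc}(\omega'\omega^{-1})}\le(j-1)!\,p^{\overline j},
\]
since the sum of $p^{\rm cyc}$ over all permutations of $j$ points is $p^{\overline j}$. Inserting these bounds in \eqref{eq:hoef} proves the lemma.
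\end{proof}

\begin{lemma}\label{le:smooth}
Let $\mu,\nu$ be distributions on $[0,1]$, let $K\ge0$ be an integer and let $1\le q<\infty$. Put
\[
h=\frac q{K+1},\qquad D^2=\sum_{k=1}^K\frac1{k^2}\Big(\int t_k\,d(\mu-\nu)\Big)^2 .
\]
\begin{itemize}
\item[{\rm(1)}] $W_q(\mu,\nu)\le C(h+D^{1/q})$.
\item[{\rm(2)}] If $\mu$ is supported on at most $p$ points and $M\ge\max\{h,W_\infty(\mu,\nu)\}$, then
\[
W_q(\mu,\nu)\le Ch+CM\big(p^{3/4}M^{-1/2}D+p^{-1/2}\big)^{1/q}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $l=\lceil q/2\rceil+1$, and let $Y$ have density proportional to the Jackson-type kernel $(\sin y/y)^{2l}$. This kernel is at least $2/3$ for $|y|\le l^{-1/2}$, and its integral against $|y|^q$ is at most $4$. Hence $\E|Y|^q\le4\sqrt l$. The characteristic function of $Y$ vanishes outside $(-2l,2l)$. So $Z=2lY/(K+1)$ is symmetric, and
\[
\|Z\|_{L^q}\le Ch,\qquad \E\cos kZ=0\quad(k\ge K+1).
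\]

Put $\theta(t)=\arccos(t-1/2)$, so that $1\le|\theta'|\le2$ on $[0,1]$. The map $\psi(y)=\arccos(\cos y)$ is $1$-Lipschitz and is the identity on $[0,\pi]$. Let $M\ge W_\infty(\mu,\nu)$. Couple $T\sim\mu$ and $T'\sim\nu$, independently of $Z$, so that $|T-T'|\le M$, and set
\[
V=\psi(\theta(T)+Z),\qquad V'=\psi(\theta(T')+Z),\qquad G(y)=\mathbb P(V\le y)-\mathbb P(V'\le y).
\]
Then $|V-\theta(T)|\le|Z|$, $|V'-\theta(T')|\le|Z|$ and $|V-V'|\le2M$. The triangle inequality and $W_q^q\le W_\infty^{q-1}W_1$ give
\begin{equation}\label{eq:interp}
W_q(\mu,\nu)\le Ch+(2M)^{1-1/q}\|G\|_{L^1(0,\pi)}^{1/q}.
\end{equation}
Moreover,
\[
\int_0^\pi G(y)\sin ky\,dy=\frac{\E\cos kV-\E\cos kV'}k=\frac{\E\cos kZ}{k}\int t_k\,d(\mu-\nu),
\]
so $\|G\|_{L^2(0,\pi)}\le D$ by Parseval's identity. Taking $M=1$ proves (1).

For (2), let $E$ be the set of points of $[0,\pi]$ within $2M+M\sqrt p$ of $\theta({\rm supp}\,\mu)$. Its length is at most $6Mp^{3/2}$. If $|Z|\le M\sqrt p$, the interval between $V$ and $V'$ lies in $E$. Therefore
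\[
\|G\|_{L^1}\le|E|^{1/2}D+2M\,\mathbb P(|Z|>M\sqrt p)\le CM^{1/2}p^{3/4}D+CMp^{-1/2},
\]
where we used $\E|Z|\le Ch\le CM$. Now apply \eqref{eq:interp}.
\end{proof}

The last lemma concerns two priors. Fix $1\le r<p$, $0<a<1$ and distributions $\nu_0,\nu_1$ on $[-1,1]$. Under prior $i\in\{0,1\}$, draw $y_1,\dots,y_r$ independently from $\nu_i$, draw an independent uniform orthonormal frame $v_1,\dots,v_r$ in $\mathbb R^p$, and let
\begin{equation}\label{eq:prior}
\Sigma=\frac12\Big(I+a\sum_{l=1}^ry_lv_lv_l^{\sf T}\Big).
\end{equation}
Let $P_i$ be the resulting mixture law of $n$ observations from $N(0,\Sigma)$.

\begin{lemma}\label{le:prior}
Suppose that $\nu_0$ and $\nu_1$ have the same moments up to order $K$.
\begin{itemize}
\item[{\rm(1)}] With $d=p-r+1$ and $b_k=\prod_{l=0}^{k-1}(n+2l)/(d+2l)$,
\[
\TV(P_0,P_1)\le r\Big(\sum_{k>K}b_ka^{2k}\Big)^{1/2}.
\]
\item[{\rm(2)}] Let $\mathcal A_0,\mathcal A_1$ be sets of PSDs at $W_q$-distance at least $\Delta$. Suppose that $\mathcal A_0$ has probability one under prior $0$ and that $\mathcal A_1$ has probability at least $1-\beta$ under prior $1$. Then every estimator has maximal Gaussian risk at least $\frac12\Delta\{1-\TV(P_0,P_1)-\beta\}$.
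\end{itemize}
\end{lemma}

\begin{proof}
Change the law of $y_1,\dots,y_r$ from $\nu_0$ to $\nu_1$ one variable at a time. At step $l$, condition on all $(y_j,v_j)$ with $j\ne l$. The components of the data along these $r-1$ vectors are independent of the remaining components, and their law is unaffected by the step. After scaling, the remaining components form a sample from $N(0,I_d+ayvv^{\sf T})$, where $v$ is uniform on the sphere of $\mathbb R^d$ and $y\sim\nu_0$ or $y\sim\nu_1$. By convexity of total variation, it suffices to compare these two rank one mixtures.

Let $\ell_{y,v}$ be the likelihood ratio of this sample with respect to $N(0,I_d)^{\otimes n}$. Under the latter law, a Gaussian integration gives
\[
\E\,\ell_{y,v}\ell_{y',v'}=\big(1-a^2yy'\langle v,v'\rangle^2\big)^{-n/2}.
\]
For independent uniform $v,v'$ we have $\E\langle v,v'\rangle^{2k}=(1/2)^{\overline k}/(d/2)^{\overline k}$. By the binomial series, the squared $L^2$ distance between the two mixture densities equals
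\[
\sum_{k\ge0}\frac{(1/2)^{\overline k}}{k!}\,b_ka^{2k}\Big(\int y^k\,d(\nu_0-\nu_1)\Big)^2\le4\sum_{k>K}b_ka^{2k}.
\]
Total variation is at most half the $L^2$ distance. Summing over the $r$ steps gives (1).

For (2), put $d_i=\min\{\Delta,\inf_{H\in\mathcal A_i}W_q(\widehat H,H)\}$, so that $d_0+d_1\ge\Delta$. The sum of the two Bayes risks is at least
\[
\int d_0\,dP_0+\int d_1\,dP_1-\beta\Delta\ge\Delta\{1-\TV(P_0,P_1)-\beta\}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th:rate}}

The upper bound is Theorem \ref{th:C}, so we prove the lower bound. Let $p_0$ be a large absolute constant.

If $p<p_0$, compare $N(0,I)$ with $N(0,(1-h)I)$, where $h=1/(4\sqrt{np})$. The Kullback--Leibler divergence between the samples is at most $nph^2/2=1/32$, so their total variation distance is at most $1/8$. The two-point bound gives $R_q\ge h/4\ge L/(16p_0)$, which suffices.

Now let $p\ge p_0$. Since $R_q$ increases with $q$, it is enough to prove $R_q\ge cLq/\Lambda$ for $1\le q\le\max\{1,\Lambda/2\}$. Put
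\[
r=\lfloor p/2\rfloor,\qquad a=L/4,\qquad \ell=\lceil4\Lambda\rceil,\qquad K=2\ell,\qquad s=\frac q{3\ell}\le\frac13 .
\]

{\em The priors.} Let $z_0,\dots,z_\ell$ be the extremal points of the Chebyshev polynomial of degree $\ell$ for the interval $[s^2,1]$. Lagrange interpolation gives weights $w_i$ with $P(0)=\sum_iw_iP(z_i)$ for all polynomials $P$ of degree at most $\ell$. The signs of the $w_i$ alternate, so
\[
\sum_i|w_i|=T_\ell\Big(\frac{1+s^2}{1-s^2}\Big)\le\Big(\frac{1+s}{1-s}\Big)^\ell\le e^{3s\ell}=e^q .
\]
The signed measure $\delta_0-\frac12\sum_iw_i(\delta_{\sqrt{z_i}}+\delta_{-\sqrt{z_i}})$ annihilates the polynomials of degree at most $K$. Its positive and negative parts have the same mass, which is at most $e^q$. Let $\nu_1$ and $\nu_0$ be these two parts, normalized. Their moments agree up to order $K$, and
\[
\nu_1(\{0\})\ge e^{-q},\qquad \nu_0((-s,s))=0 .
\]

{\em Separation.} Under prior $0$, exactly $p-r$ eigenvalues of \eqref{eq:prior} lie at distance less than $as/2$ from $1/2$. Under prior $1$, the number of eigenvalues equal to $1/2$ exceeds $p-r$ by a binomial variable of mean at least $re^{-q}$. By \eqref{eq:Lam}, $e^q\le e\sqrt{ep}$. Chebyshev's inequality then shows that the excess is at least $re^{-q}/2$ with probability at least $3/4$. On this event, any transport to a PSD drawn from prior $0$ moves a mass $e^{-q}/6$ by at least $as/2$. So we may take
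\[
\beta=\frac14,\qquad\Delta=\frac{as}2\Big(\frac{e^{-q}}6\Big)^{1/q}\ge\frac{cLq}{\Lambda}.
\]

{\em Total variation.} We claim that $\sum_{k>K}b_ka^{2k}\le p^{-4}$. Note that $p/2\le d\le p$ and $K\ge8\Lambda\ge8$.

If $n\ge d$, then $b_ka^{2k}\le(2/\gamma)^k(\gamma/16)^k=8^{-k}$. Here $\gamma\le2$, so $K\ge4\log p$ and the claim follows.

If $n<d$, then $\gamma>1$, $a=1/4$ and $b_k$ is decreasing. The sum is at most
\[
b_K16^{-K}\le\Big(\frac{n+2K}{8p}\Big)^K\le\max\Big\{\frac1{4\gamma},\frac K{2p}\Big\}^K .
\]
Since $4\gamma\ge\Gamma$, we have $(4\gamma)^{-K}\le\Gamma^{-8\Lambda}=(ep)^{-8}$. Since $K\le8\log(ep)+2$ and $p\ge p_0$, we have $(K/2p)^K\le p^{-K/2}\le p^{-4}$. This proves the claim.

Lemma \ref{le:prior} now gives $\TV(P_0,P_1)\le1/p$ and $R_q\ge\Delta/4$. \qed

\subsection{Proof of Theorem \ref{th:const}}

The hypotheses imply that $\Lambda\sim\log p/\log\gamma\to\infty$, $\Lambda=o(\log p)$ and $n=p^{1-o(1)}$. Thus, if $K=O(\Lambda)$, then $K\le n<p$ eventually, $C^K=p^{o(1)}$ and $\gamma^K=p^{K/\Lambda+o(1)}$. Fix $\eta\in(0,1/2)$.

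{\em Upper bound.} Take $K=\lfloor2(1-\eta)\Lambda\rfloor$ and $c_k(t)=T_k(2t-1)$. Cauchy's estimate on discs of radius one gives $|c_k^{(j)}|/j!\le C^k$ on $[0,1]$. For $j\le K$ we have $p^{\overline j}\le(2p)^j$ and $n^{\underline j}\ge(n/e)^j$. By Lemma \ref{le:var},
\begin{equation}\label{eq:ck}
\Var U(c_k)\le p^{-2}(C\gamma)^k\le p^{-2\eta+o(1)},\qquad 1\le k\le K .
\end{equation}
Let $\chi$ be the image, under $\theta\mapsto(1+\cos\theta)/2$, of the signed measure
\[
\frac1\pi\Big(1+2\sum_{k=1}^K\phi_kU(c_k)\cos k\theta\Big)d\theta\quad\text{on }[0,\pi].
\]
It has total mass one. If $f$ is $1$-Lipschitz on $[0,1]$, then $g(\theta)=f((1+\cos\theta)/2)$ is $\frac12$-Lipschitz. Its cosine coefficients satisfy $|a_k|\le1$ for $k\ge1$, and $\int f\,d\chi=a_0/2+\sum_k\phi_ka_kU(c_k)$. Lemma \ref{le:fav} yields
\[
\Big|\int f\,d(\chi-H_p)\Big|\le\frac\pi{4(K+1)}+\sum_{k=1}^K\Big|U(c_k)-\int c_k\,dH_p\Big| .
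\]
By duality, the right side also bounds the $L^1(0,1)$ distance between $t\mapsto\chi([0,t])$ and $t\mapsto H_p([0,t])$. Truncate the first function to take values in $[0,1]$, and then take its increasing rearrangement. Both operations are $L^1$ contractions which fix the second function. The result defines a probability distribution $\widehat H$ on $[0,1]$, and by \eqref{eq:ck},
\[
\E W_1(\widehat H,H_p)\le\frac\pi{8(1-\eta)\Lambda}+p^{-\eta+o(1)} .
\]
The last term is $o(1/\Lambda)$.

{\em Lower bound.} Take $K=\lceil2(1+\eta)\Lambda\rceil$, $\ell=\lfloor\sqrt K\rfloor$, $N=K+\ell+1$, and $\theta_l=l\pi/N$ for $0\le l<2N$. Consider the shifted Fej\'er kernel
\[
\Phi(\theta)=\sum_{|k|\le\ell}\Big(1-\frac{|k|}{\ell+1}\Big)e^{{\rm i}k(\theta-\pi/2)}\ge0,
\]
and for $i=0,1$ define
\[
\nu_i=\frac1N\sum_{l\equiv i\ ({\rm mod}\ 2)}\Phi(\theta_l)\,\delta_{\cos\theta_l}.
\]
Averaging over $N$ equally spaced points integrates trigonometric polynomials of degree less than $N$ exactly. Hence $\nu_0$ and $\nu_1$ are probability measures with equal moments up to order $K$, and
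\[
\frac1N\sum_{l\ \rm odd}\Phi(\theta_l)\sin\theta_l=\frac \ell{\ell+1}.
\]
Let $f(y)$ be the distance from $y$ to $\{\cos\theta_l:l\text{ even}\}$. Then $0\le f\le\pi/N$ on $[-1,1]$, and for odd $l$,
\[
f(\cos\theta_l)\ge\frac\pi N|\sin\theta_l|-\frac{\pi^2}{2N^2}.
\]
So $\int f\,d\nu_1=(1-o(1))\pi/N$, while $f$ vanishes on the support of $\nu_0$.

Use \eqref{eq:prior} with $a=1-\eta$ and $r=\lfloor(1-\eta)p\rfloor$. Under prior $1$, Chebyshev's inequality gives $r^{-1}\sum_lf(y_l)\ge(1-o(1))\pi/N$ with probability tending to one. Integrate the $1$-Lipschitz function $t\mapsto(a/2)f((2t-1)/a)$ against the two PSDs. The $p-r$ unperturbed eigenvalues cancel, so we may take $\beta=o(1)$ and
\[
\Delta=(1-o(1))(1-\eta)^2\frac{\pi}{2N}.
\]
Eventually $d\ge\eta p>n\ge K$, so $b_k$ is decreasing and
\[
\sum_{k>K}b_ka^{2k}\le\frac{1}{1-a^2}\Big(\frac3{\eta\gamma}\Big)^K=p^{-2-2\eta+o(1)} .
\]
By Lemma \ref{le:prior}, $\TV(P_0,P_1)\to0$, and the Gaussian minimax risk is at least
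\[
(1-o(1))\frac{(1-\eta)^2}{1+\eta}\cdot\frac{\pi}{8\Lambda}.
\]
Letting $\eta\to0$ in both bounds completes the proof. \qed

\subsection{Proof of Theorem \ref{th:C}}\label{sec:pfC}

Put $A=196e^2\kappa$, and choose $\varepsilon\in(0,1/2]$ so that $\varepsilon(1+2\sqrt A)+A\varepsilon^2\le1/8$. By \eqref{eq:Lam}, $K\le\sqrt n$ if $\gamma\le1$, and $K\le n$ if $\gamma>1$. We first show that
\begin{equation}\label{eq:J}
\E J(H_p)^2\le C .
\end{equation}

{\em The pilot.} If $n<4p$, then $W_\infty(\widetilde H,H_p)\le1\le2L$. Otherwise each block mean in S1 has variance at most $8\kappa\gamma$, by (b) with the matrix $vv^*$. A median can deviate from $v^*\Sigma v$ by more than a given amount only if at least $2p$ block means do. For $\xi=\max_{v\in\mathcal N}|m_v-v^*\Sigma v|$, Chebyshev's inequality and a union bound give
\[
\mathbb P\big(\xi>t\sqrt{8\kappa\gamma}\big)\le81^p\,2^{4p}\,t^{-4p}=(6/t)^{4p}.
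\]
Thus $\E\xi^2\le C\gamma$. Weyl's inequality and the net property give $W_\infty(\widetilde H,H_p)\le\|\widetilde\Sigma-\Sigma\|\le4\xi$. In both cases, $\E W_\infty(\widetilde H,H_p)^2\le CL^2$.

{\em The Chebyshev moments.} On the disc $|z|\le3/4$ the derivative of $\arccos$ has modulus at most $2$. For $1\le j\le k$, it follows that $|T_k|\le e^{j/2}$ within distance $j/(4k)$ of $[-1/2,1/2]$. Cauchy's estimate gives
\[
\max_{[0,1]}|t_k^{(j)}|\le j!\,e^{j/2}(4k/j)^j\le(7k)^j .
\]
Apply Lemma \ref{le:var}, using $j\le2^j$, $n^{\underline j}\ge(n/e)^j$ and $p^{\overline j}\le(2p)^j+(2e)^jj!$. This gives
\begin{equation}\label{eq:vk}
p^2\Var U(t_k)\le\sum_{j=1}^k\frac{(A\gamma k^2)^j}{(j!)^2}+\sum_{j=1}^k\frac{(Ak^2/n)^j}{j!},
\end{equation}
and the second sum can be omitted if $k\le p$, since then $p^{\overline j}\le(2p)^j$.

Let $\gamma\le1$ and $k\le K$. Then $k\sqrt\gamma\le\varepsilon\log(ep)$ and $k^2/n\le\varepsilon^2\log(ep)$. So \eqref{eq:vk} is at most
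\[
A\gamma k^2\big(e^{2k\sqrt{A\gamma}}+e^{Ak^2/n}\big)\le2A\gamma k^2(ep)^{1/8},
\]
and we note that $K\gamma\le L\log(ep)$. If instead $\gamma>1$, then $K\le n<p$, and
\[
p^2\Var U(t_k)\le\gamma^ke^{2k\sqrt A}\le\Gamma^{K(1+2\sqrt A)}\le(ep)^{1/8}.
\]
In both cases $\sum_{k\le K}k^{-2}\Var U(t_k)\le CLp^{-7/4}$. Together with the bound for the pilot, this proves \eqref{eq:J}.

{\em Conclusion.} Put $\zeta=1+J(H_p)$. Since $J(\widehat H_{\rm C})\le J(H_p)$, the triangle inequality gives
\[
W_\infty(\widehat H_{\rm C},H_p)\le2L\zeta,\qquad D\le2\sqrt L\,p^{-7/8}\zeta,
\]
where $D$ is as in Lemma \ref{le:smooth} with $\mu=H_p$ and $\nu=\widehat H_{\rm C}$. The first bound proves the theorem for $q\ge\Lambda$. For $q<\Lambda$ we have $h\le qL/(\varepsilon\Lambda)\le L/\varepsilon$. Lemma \ref{le:smooth}(2) with $M=2L\zeta/\varepsilon$ then yields
\[
W_q(\widehat H_{\rm C},H_p)\le\frac{CLq}\Lambda+CL\zeta^2p^{-1/(8q)} .
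\]
Finally $p^{-1/(8q)}\le Cq/\log(ep)\le Cq/\Lambda$, and we take expectations using \eqref{eq:J}. \qed

\subsection{Proof of Theorem \ref{th:MP}}

Let $H^\circ$ be obtained by rounding the atoms of $H_p$ to the grid. For $s\ge0$ the function $t/(1+ts)$ is $1$-Lipschitz on $[0,1]$, so
\begin{equation}\label{eq:round}
W_\infty(H^\circ,H_p)\le1/p,\qquad|r_j(H^\circ)-r_j(H_p)|\le\gamma/p .
\end{equation}
Define $e_n\ge0$ by $e_n^2=m^{-1}\sum_j(r_j(H^\circ)/\gamma)^2$. The proof rests on a deterministic stability property of the MP equation on the real line.

\begin{proposition}\label{pr:stab}
Suppose that $\us_n(-10)\ge s_*>0$, and let $N$ be an integer with $1\le N\le m/2$. If $e_n\le(s_*^2/6)^N$, then $W_q(\widehat H_{\rm MP},H^\circ)\le Cq/N$ for all $1\le q<\infty$.
\end{proposition}

\begin{proof}
Let $\chi=\widehat H_{\rm MP}-H^\circ$ and $g(s)=\int t(1+ts)^{-1}d\chi(t)$. This function is analytic in the unit disc, and $|g|\le20$ for $|s|\le9/10$. We have $\gamma g(s_j)=r_j(H^\circ)-r_j(\widehat H_{\rm MP})$, so the definition of the estimator gives $m^{-1}\sum_jg(s_j)^2\le4e_n^2$. Hence $|g(s_j)|\le3e_n$ for at least half of the indices. Choose $N$ such indices with gaps at least $\lfloor m/(2N)\rfloor\ge m/(4N)$.

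On $[-10,-5]$ we have $s_*\le\us_n\le1/5$, and $\us_n'\ge\us_n^2$ by Jensen's inequality. The chosen points $s_j$ therefore lie in $(0,1/5]$ and have gaps at least $s_*^2/N$. Let $P$ be the polynomial of degree less than $N$ that interpolates $g$ at these points. For $|s|=1/5$, Lagrange's formula gives
\[
|P(s)|\le3e_n\Big(\frac{2N}{5s_*^2}\Big)^{N-1}\sum_{l=1}^N\frac1{(l-1)!\,(N-l)!}\le3e_n\Big(\frac3{s_*^2}\Big)^N\le3\cdot2^{-N}.
\]
Hermite's remainder formula on the circle of radius $9/10$ gives $|g(s)-P(s)|\le26(4/7)^N$. So $|g|\le29(4/7)^N$ on $|s|=1/5$.

Since $g(s)=\sum_{k\ge1}(-s)^{k-1}\int t^kd\chi$, Cauchy's estimate yields $|\int t^kd\chi|\le6\cdot5^k(4/7)^N$. By the three-term recurrence, the absolute values of the coefficients of $t_k$ sum to at most $4^k$. For $k\le K=\lfloor N/10\rfloor$ we obtain
\[
\Big|\int t_k\,d\chi\Big|\le6\cdot20^{N/10}(4/7)^N\le6\,(4/5)^N .
\]
Lemma \ref{le:smooth}(1) bounds $W_q$ by $C\{q/N+(4/5)^{N/q}\}\le Cq/N$.
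\end{proof}

{\em Proof of part (1).} We bound the residuals by the usual leave-one-out argument. Fix $j$, and write $v=-u_j\in[5,10]$, $s=s_j$, $b=vs$ and
\[
G=(S_n+v)^{-1},\quad G_i=(S_n-\x_i\x_i^*/n+v)^{-1},\quad M=(v+b\Sigma)^{-1},\quad\beta_i=\frac1{1+\x_i^*G_i\x_i/n}.
\]
Then $0<\beta_i\le1$ and $G\x_i=\beta_iG_i\x_i$. Also
\[
b=1-\gamma+\frac vn\tr G=1-\frac1n\tr S_nG=\frac1n\sum_i\beta_i .
\]
Using $M-G=G(S_n-b\Sigma)M$, we get
\begin{equation}\label{eq:res}
s\,r_j(H_p)=\frac vn\tr(M-G)=\frac v{n^2}\sum_{i=1}^n\beta_i\big(\x_i^*MG_i\x_i-\tr\Sigma MG\big).
\end{equation}
Let $b_i=1-\gamma+(v/n)\tr G_i$ and $M_i=(v+b_i\Sigma)^{-1}$. Both $M_i$ and $G_i$ are independent of $\x_i$. The matrix $G_i-G$ is non-negative with trace at most $1/v$. Hence $0\le b_i-b\le1/n$ and $\|M-M_i\|\le1/n$. All four resolvents have norm at most one, so the $i$th summand in \eqref{eq:res} has modulus at most
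\[
|\x_i^*M_iG_i\x_i-\tr\Sigma M_iG_i|+\x_i^*\x_i/n+\gamma+1 .
\]
Apply (b$'$) to the Hermitian and skew-Hermitian parts of $M_iG_i$. This gives
\[
\E|s\,r_j(H_p)|\le\frac{10}n\big(2\kappa p^{1-\tau}+2\gamma+1\big)\le C\gamma n^{-\tau}.
\]
The definition of $r_j$ shows that $|s\,r_j(H_p)|\le1+\gamma\le C\gamma$. Therefore $\E(s\,r_j(H_p)/\gamma)^2\le Cn^{-\tau}$.

By (b$'$) with the identity matrix, the event $\mathcal E=\{n^{-1}\tr S_n\le2\gamma\}$ fails with probability at most $\kappa p^{-\tau}$. On $\mathcal E$, Jensen's inequality gives
\[
s_j\ge\us_n(-10)\ge(10+2\gamma)^{-1}\ge s_*:=\Gamma^{-3}.
\]
With \eqref{eq:round}, it follows that $\E[e_n^2\mathbf 1_{\mathcal E}]\le C\Gamma^6n^{-\tau}$. Thus, outside an event of probability $Cn^{-\tau/2}$, both $\mathcal E$ and $e_n\le\Gamma^3n^{-\tau/4}$ hold.

Since $\gamma\ge\gamma_0$, we have $\rho_q\ge c\min\{1,q/\Lambda\}$. As $W_q\le1$, we may assume that $q<\infty$ and that $\Lambda$ exceeds a large constant. Put
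\[
N=\Big\lfloor\frac{\tau\log n}{44\log\Gamma}\Big\rfloor .
\]
By \eqref{eq:Lam}, $N\ge\max\{1,c\Lambda\}$, and clearly $N\le m/2$. Moreover, $\Gamma^3n^{-\tau/4}\le\Gamma^{-8N}\le(s_*^2/6)^N$. Proposition \ref{pr:stab} and \eqref{eq:round} give
\[
\E W_q(\widehat H_{\rm MP},H_p)\le\frac{Cq}\Lambda+Cn^{-\tau/2}+\frac1p\le\frac{Cq}\Lambda,
\]
which proves (1).

{\em Proof of part (2).} Let $\gamma_\infty=\lim p/n$. By \citet{Sil95} and Theorem 2.1 of \citet{Li13}, almost surely $\us_n$ converges on the negative axis to a positive function $\us$ satisfying
\[
u=-\frac1{\us(u)}+\gamma_\infty\int\frac t{1+t\us(u)}\,dH(t).
\]
By equicontinuity, the convergence is uniform on $[-10,-5]$, and so is the convergence of the integrals when $H$ is replaced by $H^\circ$. Hence $e_n\to0$, while $\us_n(-10)$ stays bounded away from zero. For every fixed $N$, Proposition \ref{pr:stab} gives $\limsup_nW_q(\widehat H_{\rm MP},H^\circ)\le Cq/N$. Since $W_q(H^\circ,H)\to0$, the result follows. \qed

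\end{document}
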